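# Maximum Waring rank is asymptotic to generic rank in four or more variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum Waring rank of real or complex forms of degree $d\ge3$ in $n\ge4$ variables is $1+o(1)$ times the generic rank, uniformly as $n+d\to\infty$. The best previous factor was $2$. For fixed $n\ge4$ the maximum rank is $d^{n-1}/n!+O(d^{n-2})$, which answers a question raised by De Paris. We also show that the maximum rank of $n\times n\times n$ tensors is $n^2/3+\Theta(n)$, improving the error term $O(n^{3/2})$ of Buczyński and Michałek, and we extend this to tensors of every order.

## 1. Introduction

Throughout, $K$ is $\mathbb R$ or $\mathbb C$. Let $r_{\max}(n,d)$ be the least $r$ such that *every* form of degree $d$ in $n$ variables over $K$ is a linear combination of $r$ $d$th powers of linear forms. Finding it is the little Waring problem for polynomials. Let $g(n,d)$ be the rank of a *general* complex form, and put
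$$G(n,d)=\frac1n\binom{n+d-1}{d}=\frac1d\binom{n+d-1}{n}.$$
Over both fields, $G\le g\le r_{\max}$.

Alexander and Hirschowitz [AH] proved that $g=\lceil G\rceil$, except that $g(n,2)=n$ and that $g=\lceil G\rceil+1$ for $(n,d)=(3,4),(4,4),(5,4),(5,3)$. In particular,
$$g\le 2G\quad(d\ge1),\qquad g\le G+2\quad(d\ge3).\tag{1}$$

### Previous results

Blekherman and Teitler [BT] proved $r_{\max}\le2g$ over both fields. Buczyński, Han, Mella and Teitler [BHMT] obtained $2g-1$ over $\mathbb C$. The bounds of Jelisiejew [J] and Ballico–De Paris [BD] are better only in small cases. For cubics, Li [L1, L2] proved
$$r_{\max}(n,3)\le2g(n-1,3)+1=n^2/3+O(n).$$
To my knowledge, the asymptotic factor $2$ has not been improved for any fixed $n\ge4$ or any fixed $d\ge3$.

For binary forms, $r_{\max}(2,d)=d$. De Paris [DP] proved $r_{\max}(3,d)=d^2/4+O(d)$ over $\mathbb C$. Thus $r_{\max}/g$ tends to $2$ for $n=2$ and to $3/2$ for $n=3$. He expected that $r_{\max}(n,d)=c_nd^{n-1}+O(d^{n-2})$ for every $n$. He noted that $c_n$, if it exists, lies between $1/n!$ and $2/n!$.

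Let $R_k(n)$ be the maximum tensor rank in $(K^n)^{\otimes k}$. Buczyński and Michałek [BM] recently proved $R_3(n)=n^2/3+O(n^{3/2})$, improving the classical bound $n(n+1)/2$. They also treat rectangular three-way formats and algebraically closed fields of any characteristic.

### New results

**Theorem A.** There is an absolute constant $C$ such that, for all $n\ge4$ and $d\ge3$,
$$G(n,d)\le r_{\max}(n,d)\le\bigl(1+C(n+d)^{-1/6}\bigr)\,G(n,d).$$

This follows from three sharper estimates.

**Theorem B.** Let $n\ge4$, $d\ge3$ and $\mu=\min(n,d)$. Then:

- **(a)** $r_{\max}(n,d)\le G\bigl(n,\ d+\binom n2-3\bigr)$.
- **(b)** $r_{\max}(n,d)\le\exp(2d^4/n)\,G(n,d)$.
- **(c)** $r_{\max}(n,d)\le\bigl(1+C'\frac{\log\mu}{\mu}\bigr)G(n,d)$, with $C'$ absolute.

By (a), De Paris's constant exists and $c_n=1/n!$ for every $n\ge4$. By (b), $r_{\max}(n,d)=n^{d-1}/d!+O_d(n^{d-2})$. For example, the maximum rank of cubics is $n^2/6+O(n)$.

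**Theorem C.** For fixed $k\ge3$,
$$R_k(n)=\frac{n^{k-1}}k+\Theta_k(n^{k-2}).$$
Moreover, $R_k(n)\sim n^k/(k(n-1)+1)$ as $n+k\to\infty$ with $n\ge2$ and $k\ge3$.

We do not determine exact maximum ranks, and the constants in the error terms are not optimized.

### Method

The starting point is Li's proof of his cubic bound [L1, §5 and §7.4]. He handles one polar of the cubic with a degenerating family of cubes. The rescaled remainder then lies near a sum of cubes at which the summation map is a submersion. He obtains that sum by adding cubes together with their negatives, which costs the factor $2$.

Lemma 2 below extends this combination of degeneration and submersion to any hyperplane cut of a set of monomials, in a form that can be iterated. We then cut the monomials into pieces on which cancellation costs almost nothing.

## 2. Regular zeros

Let $L$ be a finite-dimensional space of polynomials on $K^m$. A polynomial $f$ is *singular* at $p$ if $f(p)=0$ and $\nabla f(p)=0$.

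A list $p_1,\dots,p_r\in K^m$, with repetitions allowed, is *regular* for $L$ if no nonzero $f\in L$ is singular at every $p_i$. It is a *regular zero* if, in addition, there are nonzero weights $c_i\in K$ with
$$\sum_i c_if(p_i)=0\qquad\text{for all }f\in L.$$
Let $\gamma(L)$ be the least length of a regular list, and $\rho(L)$ the least length of a regular zero. For a set $A$ of monomials, write $\rho(A)=\rho(\operatorname{span}A)$.

Consider the map
$$\Phi(c,p)=\sum_i c_i\operatorname{ev}_{p_i}\in L^*.$$
When all $c_i\ne0$, the annihilator of the image of $d\Phi$ consists of the $f\in L$ singular at every $p_i$. So a regular zero is a zero of $\Phi$, with nonzero weights, at which $\Phi$ is a submersion.

Let $S_{n,d}$ be the space of forms of degree $d$ in $n$ variables. Let $P_{m,d}$ be the space of polynomials of degree at most $d$ in $m$ variables. "General" means lying in a suitable nonempty Zariski open set. Regularity is a Zariski open condition, and real points are Zariski dense. We use four elementary facts.

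**(F1)** If $L'\subseteq L$, then $\rho(L')\le\rho(L)$. Also $\rho(L)\le2\gamma(L)$: use each point twice, with weights $1$ and $-1$.

**(F2)** If $L\subseteq S_{n,d}$ and $L'$ is obtained by setting one variable equal to $1$, then $\rho(L)\le\rho(L')$. This holds because the substitution is injective on $S_{n,d}$.

**(F3)** For $d\ge1$, $\gamma(S_{n,d})=\gamma(P_{n-1,d})=g(n,d)$. This is Terracini's lemma together with Euler's identity. Likewise, for a full space of multilinear forms, $\gamma$ is the generic complex tensor rank.

**(F4)** For a monomial $x^b$, we have $\rho(x^bL)\le2\gamma(L)$. If $L$ is invariant under translations of $K^m$, then $\rho(x^bL)\le\rho(L)$. Indeed, by genericity or by translation, we may assume that all coordinates of all points are nonzero. At such points $x^bf$ is singular exactly when $f$ is, and we may divide the weights by $p_i^b$.

The next criterion is stated in [BM, Lemma 2.1] and is also used in [BS].

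**Lemma 1.** We have $r_{\max}(n,d)\le\rho(S_{n,d})$. Similarly, $R_k(n)\le\rho(L)$, where $L$ is the space of multilinear forms on $(K^n)^k$.

*Proof.* Identify $S_{n,d}^*$ with forms so that $\operatorname{ev}_p$ is $(p\cdot x)^d$. If there is a regular zero of length $r$, the image of $\Phi$ contains a neighbourhood of $0$. All forms in this neighbourhood have rank at most $r$, and rank is invariant under nonzero scaling. In the tensor case the evaluations are the decomposable tensors, and the proof is the same. ∎

The following lemma is an analogue, for maximum rank, of Draisma's tropical method for generic rank [Dr]. Brosch and Shapiro [BS] also use a weight degeneration to construct a regular zero, for a different Waring problem.

**Lemma 2 (cutting).** Let $A$ be a finite set of monomials in $m$ variables, and let $w\in\mathbb Z^m$ and $s\in\mathbb Z$. Put $A_+=\{x^a\in A:w\cdot a>s\}$ and $A_-=A\setminus A_+$. Then
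$$\rho(A)\le\rho(A_+)+\rho(A_-).$$

*Proof.* The function $\lambda(a)=2w\cdot a-2s-1$ is positive on $A_+$ and negative on $A_-$. Let $z_\pm$ be variable weighted lists of lengths $\rho(A_\pm)$, and write $\Phi_a(z)=\sum_i c_ip_i^a$. Define a map $\Psi_\varepsilon$ to $K^A$ by
$$\Psi_{\varepsilon,a}(z_+,z_-)=
\begin{cases}
\Phi_a(z_+)+\varepsilon^{2|\lambda(a)|}\Phi_a(z_-),&x^a\in A_+,\\
\Phi_a(z_-)+\varepsilon^{2|\lambda(a)|}\Phi_a(z_+),&x^a\in A_-.
\end{cases}$$
Regular zeros for $A_+$ and $A_-$ give a zero of $\Psi_0$ at which it is a submersion. By the implicit function theorem, $\Psi_\varepsilon$ has such a zero for small $\varepsilon\ne0$, and its weights are still nonzero.

The substitution
$$(c,p)\mapsto\bigl(\tau^{-2s-1}c,\ (\tau^{2w_j}p_j)_j\bigr)$$
multiplies $cp^a$ by $\tau^{\lambda(a)}$. Apply it to $z_+$ with $\tau=\varepsilon^{-1}$ and to $z_-$ with $\tau=\varepsilon$, and concatenate the two lists. The value of $\Phi_a$ on the result is
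$$\varepsilon^{-|\lambda(a)|}\,\Psi_{\varepsilon,a}(z_+,z_-).$$
Thus $\Phi$ and $\Psi_\varepsilon$ differ by invertible diagonal changes of coordinates in source and target. Hence $A$ has a regular zero of the required length. ∎

For spaces $L,L'$ of polynomials in disjoint variables, $L\otimes L'$ denotes the span of the products.

**Lemma 3.** For nonzero $L$, we have $\rho(L\otimes L')\le(\dim L+1)\,\gamma(L')$.

*Proof.* Choose $\dim L+1$ general points $z_i$. Any $\dim L$ of their evaluations form a basis of $L^*$, so there is a relation $\sum c_i\operatorname{ev}_{z_i}=0$ with all $c_i\ne0$. Let $(y_j)$ be regular for $L'$, and give $(z_i,y_j)$ the weight $c_i$. The weighted sum of evaluations vanishes. If $f$ is singular at all these points, then $f(z_i,\cdot)=0$ for every $i$, and so $f=0$. ∎

## 3. A fixed number of variables

We first construct an almost optimal regular zero in three affine variables. It is indexed by the triangles of a regular odd polygon that contain its centre, a configuration familiar from extremal hypergraph theory [FF].

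**Proposition 4.** If $0\le e\le2k-3$, then
$$\rho(P_{3,e})\le\frac{k(k+1)(2k+1)}6.$$
Consequently $\rho(P_{3,e})\le\frac14\binom{e+6}3$ for all $e\ge0$.

*Proof.* Put
$$\pi(u,v,w)=(u+v+w,\ uv+uw+vw,\ uvw).$$
For $f\in P_{3,e}$, the polynomial $F=f\circ\pi$ is symmetric and has degree at most $e$ in each variable. It is zero only if $f=0$.

Let $M=2k+1$, and identify $\mathbb Z/M$ with $\{0,\dots,2k\}\subset K$. A three-element subset cuts the cycle $\mathbb Z/M$ into three arcs. Call it *central* if every arc has length at most $k$. Each noncentral triple is uniquely of the form $\{i,i+a,i+b\}$ with $0<a<b\le k$. So the number of central triples is
$$\binom M3-M\binom k2=\frac{k(k+1)(2k+1)}6.$$
We show that the points $\pi(i,j,l)$, for $\{i,j,l\}$ central, form a regular zero.

*The relation.* Put $\beta_i=(-1)^i\binom{2k}i$. Then $\sum_i\beta_i\varphi(i)=0$ for every polynomial $\varphi$ of degree less than $2k$. Define
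$$Q(i,j,l)=\beta_i\beta_j\beta_l\,(i-j)(j-l)(l-i)\,F(i,j,l).$$
This function is alternating. Since $e+2<2k$, its sum over any one index is zero.

Let $\sigma(i,j)$ be the representative of $j-i$ modulo $M$ in $[-k,k]$, and put
$$W(i,j,l)=\sigma(i,j)+\sigma(j,l)+\sigma(l,i).$$
Then $W$ is alternating. It equals $\pm M$ on central triples and $0$ on all others. Each of its three terms omits one index, so
$$\sum_{i,j,l}W(i,j,l)\,Q(i,j,l)=0.$$
Since $WQ$ is symmetric, this is a linear relation among the values $f(\pi(i,j,l))$ at central triples. Its coefficients are nonzero and independent of $f$.

*Regularity.* Suppose $f$ is singular at all our points. By the chain rule, $F$ is singular at every central triple. We claim that $F(i,j,\cdot)=0$ whenever $i\ne j$. We use downward induction on the cyclic distance $\delta\in\{1,\dots,k\}$ between $i$ and $j$.

By symmetry, assume $j\equiv i+\delta$. Consider $l\equiv i+s$ in three disjoint ranges.

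- If $k<s\le k+\delta$, the triple $\{i,j,l\}$ is central. So $F(i,j,\cdot)$ has a double zero at $l$.
- If $\delta<s\le k$, the distance from $i$ to $l$ is $s>\delta$. So $F(i,j,l)=0$ by induction.
- If $k+\delta<s\le2k$, the distance from $j$ to $l$ is $M-s+\delta\in(\delta,k]$. So $F(i,j,l)=0$ by induction.

The last two ranges are empty when $\delta=k$, which starts the induction. We have found $2\delta+2(k-\delta)=2k>e$ zeros, counted with multiplicity. This proves the claim.

For each $i$, the polynomial $F(i,v,w)$ now vanishes identically in $w$ for $2k>e$ values of $v$. So it is zero. As this holds for $2k+1$ values of $i$, we get $F=0$.

For the last assertion, choose $k$ with $2k\in\{e+3,e+4\}$. ∎

For odd $d$, this already gives $r_{\max}(4,d)\le(d+3)(d+4)(d+5)/24$.

The next lemma adds a variable without any loss: it preserves the ratio of $\rho(L)$ to the parameter count $\dim L/(m+1)$.

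**Lemma 5.** If $L$ is a translation-invariant space of polynomials on $K^m$, then
$$\rho(L\otimes P_{1,m+1})\le(m+1)\,\rho(L).$$

*Proof.* Let $Z_0$ be a shortest regular zero for $L$. Put $Z_j=Z_0+\varepsilon\mathbf e_j$ for $1\le j\le m$. Each $Z_j$ is a regular zero for $L$. As $\varepsilon\to0$, the linear map
$$f\longmapsto\Bigl(f(p),\ \frac{f(p+\varepsilon\mathbf e_j)-f(p)}{\varepsilon}\Bigr)_{p\in Z_0,\ 1\le j\le m}$$
tends to an injective map on $L$. So we can fix $\varepsilon\ne0$ such that no nonzero element of $L$ vanishes on $Z_0\cup\dots\cup Z_m$.

Take the points of $Z_j\times\{j\}$ for $0\le j\le m$, with their original weights. The weighted evaluations cancel in each layer.

Suppose $f(x,y)\in L\otimes P_{1,m+1}$ is singular at all these points. Then $f(\cdot,j)=0$ for each $j$. Hence
$$f=f_0(x)\prod_{j=0}^m(y-j)\qquad\text{with }f_0\in L.$$
The conditions $\partial_yf=0$ force $f_0$ to vanish on every $Z_j$. Thus $f_0=0$. ∎

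**Proof of Theorem B(a).** Put $m=n-1$. Use the variables $x=(x_1,x_2,x_3)$ and $y=(y_4,\dots,y_m)$. Let
$$U=\prod_{i=4}^m\{0,\dots,i\},\qquad L_e=\operatorname{span}\{x^ay^u:\ |a|\le e,\ u\in U\}.$$
For $m=3$, the set $U$ has one element.

The space $L_e=P_{3,e}\otimes P_{1,4}\otimes\dots\otimes P_{1,m}$ is translation-invariant, as are the partial products. Proposition 4 and repeated use of Lemma 5 give
$$\rho(L_e)\le\Bigl(\prod_{i=4}^m i\Bigr)\frac14\binom{e+6}3=\frac{|U|}n\binom{e+6}3.$$

Cut the monomials of $P_{m,d}$ by dividing the exponent range of each $y_i$ into consecutive intervals of $i+1$ integers. The pieces are indexed by the vectors $b\ge0$ with $(i+1)\mid b_i$ and $|b|\le d$. The piece indexed by $b$ lies in $y^bL_{d-|b|}$. By Lemma 2, (F1) and (F4),
$$\rho(P_{m,d})\le\frac1n\sum_b|U|\binom{d-|b|+6}3.$$
The sum counts the monomials $x^ay^{b+u}$ with $u\in U$ and $|a|\le d-|b|+3$. These monomials are distinct, and their degrees are at most
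$$d'=d+3+\sum_{i=4}^m i=d+\binom n2-3.$$
Hence $\rho(P_{m,d})\le\frac1n\dim P_{m,d'}=G(n,d')$. Apply (F2) and Lemma 1. ∎

**Remark (three variables).** Put $a=\lfloor(d+3)/2\rfloor$ and $b=\lceil(d+3)/2\rceil$. An $a\times b$ integer grid is a regular zero for $P_{2,d}$. The relation is the product of the finite differences of orders $a-1$ and $b-1$. A polynomial of degree at most $d$ singular on the grid vanishes on all $a+b>d$ grid lines, so it is zero.

Thus $r_{\max}(3,d)\le\lfloor(d+3)^2/4\rfloor$. Some monomial has complex rank $\lfloor(d+1)^2/4\rfloor$ by [CCG]. So De Paris's value $c_3=1/4$ also holds over $\mathbb R$.

## 4. A fixed degree

For a vector space $H$ and $v=(v_1,\dots,v_k)\in H^k$, put
$$E_i(v)=v_1\otimes\dots\otimes v_{i-1}\otimes H\otimes v_{i+1}\otimes\dots\otimes v_k.$$
Call this a *fibre in direction $i$*. The next lemma is a splitting argument of the kind used for generic ranks in [St, AOP].

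**Lemma 6.** Let $k\ge3$, $h=k(k-1)$, $t=h^{k-1}/k$ and $H=K^h$. For general $v^{i,j}\in H^k$,
$$\sum_{i=1}^k\sum_{j=1}^tE_i(v^{i,j})=H^{\otimes k}.$$

*Proof.* The condition is open, so one example suffices. Write $H^{\otimes k}=H\otimes W$, where $W$ is the product of the factors $2,\dots,k$. The number $u=t/k=(k-1)h^{k-2}/k$ is an integer because $k\ge3$.

For each $i\ge2$, the space $W$ is the direct sum of its $h^{k-2}$ coordinate fibres in direction $i$. Let $Q_i$ be the sum of $u$ of them. Then $\dim Q_i=uh=\dim W-t$.

Decomposable tensors span $W$, so each $Q_i$ has a complement spanned by $t$ of them. Hence $t$ general decomposable tensors span a common complement $P$ to all the $Q_i$.

Split the first factor as $H=H_2\oplus\dots\oplus H_k$ with $\dim H_i=k$. Then
$$H\otimes W=H\otimes P+\sum_{i=2}^kH_i\otimes Q_i.$$
Here $H\otimes P$ is a sum of $t$ fibres in direction $1$, and $H_i\otimes Q_i$ is a sum of $ku=t$ fibres in direction $i$. ∎

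**Proof of Theorem B(b).** Take $h$ and $t$ from Lemma 6 with $k=d$. Put $q=\lceil n/h\rceil$ and $N=qh$. Since $S_{n,d}\subseteq S_{N,d}$, it suffices to bound $\rho(S_{N,d})$.

Divide the variables into $q$ groups of size $h$, so that $K^N=V_1\oplus\dots\oplus V_q$. Let $A$ be the set of monomials of degree $d$ that have degree at most one in each group.

*The set $A$.* An element of $\operatorname{span}A$ is a sum $f=\sum_If_I$. Here $I$ runs over the $d$-subsets of $\{1,\dots,q\}$, and $f_I$ is multilinear on $\prod_{i\in I}V_i$.

For each $(d-1)$-subset $J$, choose $t$ general points of $\bigoplus_{j\in J}V_j$. Every monomial of $A$ vanishes at all these points. So the required relation holds with any weights.

Suppose $f$ is singular at all the points. Fix $I$ and $i\in I$. At a point belonging to $J=I\setminus\{i\}$, only $f_I$ contributes to the derivatives along $V_i$. Thus $f_I$, viewed as a functional on $\bigotimes_{i\in I}V_i$, vanishes on $t$ fibres in each direction. Different directions use different sets $J$, so these fibres are jointly general. Lemma 6 gives $f_I=0$. Therefore
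$$\rho(A)\le t\binom q{d-1}\le\frac{N^{d-1}}{d!}\le G(N,d).$$

*The other monomials.* Starting from all monomials of degree $d$, take each group in turn and cut off the remaining monomials of degree at least two in that group. What is left at the end is $A$.

Cut each removed set further, first by the first variable $x_i$ of the group that divides the monomial, and then by the first variable $x_j$ of the group that divides the quotient. These cuts only test inequalities on single exponents, so Lemma 2 applies.

We obtain at most $q\binom{h+1}2$ pieces, each contained in some $x_ix_jS_{N,d-2}$. By (F3), (F4) and (1), each piece has
$$\rho\le2g(N,d-2)\le4G(N,d-2)\le\frac{4h}{N^2}G(N,d).$$

Lemma 2 now gives
$$\rho(S_{N,d})\le\Bigl(1+\frac{2h(h+1)}N\Bigr)G(N,d)\le\Bigl(1+\frac{2h(h+1)}n\Bigr)\Bigl(1+\frac hn\Bigr)^{d-1}G(n,d).$$
Since $2h(h+1)+h(d-1)\le2d^4$, the result follows. ∎

For $d=3$ and $6\mid n$, the same count gives $r_{\max}(n,3)\le12\binom q2+42q=n^2/6+6n$.

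## 5. Both parameters large

**Proof of Theorem B(c).** By Lemma 1, (F1), (F3) and (1), we have $r_{\max}\le4G$. So we may assume that $\mu$ is large. Put
$$\theta=\frac d{n+d-1},\qquad s=\Bigl\lceil\frac{d\log_2\mu}{\mu-1}\Bigr\rceil,\qquad e=d-s-1.$$
Then $d/e=1+O(\log\mu/\mu)$ and $e-1\ge d/2\ge2$. Since $1+z\ge2^z$ on $[0,1]$, we have $\theta\le2^{-(\mu-1)/d}$. Hence
$$\theta^s\le1/\mu,\qquad\theta^{e-1}\le2^{-(\mu-1)/2}.\tag{2}$$

Successive cuts divide the monomials of degree $d$ into the sets
$$A_i=\{x^a:\ a_1+\dots+a_{i-1}\le s<a_1+\dots+a_i\},\qquad1\le i\le n.$$
Setting $x_i=1$ maps $A_i$ into $P_{i-1,s}\otimes P_{n-i,e}$. Put $D_i=\dim P_{i-1,s}=\binom{i-1+s}s$. Lemmas 2 and 3, with (F2), (F3) and (1), give
$$\rho(S_{n,d})\le\sum_{i=1}^n(D_i+1)\bigl(G(n-i+1,e)+2\bigr).$$

We estimate three parts of this sum. First, $eG(j,e)$ is the coefficient of $z^j$ in $(1-z)^{-e}$, and $D_i$ is the coefficient of $z^{i-1}$ in $(1-z)^{-s-1}$. Therefore
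$$\sum_iD_i\,G(n-i+1,e)\le\frac1e\binom{n+d-1}n=\frac de\,G(n,d).$$
Second,
$$\sum_iG(n-i+1,e)\le\frac1e\binom{n+e}n=\frac de\,G(n,d)\prod_{j=e+1}^{d-1}\frac j{n+j}\le\frac de\,\theta^s\,G(n,d).$$
Third, using $n\theta\le\mu$,
$$2\sum_i(D_i+1)\le4\binom{n+s}{s+1}=4n\,G(n,d)\prod_{j=s+2}^d\frac j{n+j-1}\le4\mu\,\theta^{e-1}G(n,d).$$
By (2), the total is $\bigl(1+O(\log\mu/\mu)\bigr)G(n,d)$. ∎

**Proof of Theorem A.** Put $\nu=\max(n,d)$.

- If $n\le\nu^{1/5}$, then $d=\nu$. Part (a) gives $r_{\max}/G\le(1+n^2/d)^{n-1}\le\exp(\nu^{-2/5})$.
- If $d\le\nu^{1/5}$, then $n=\nu$. Part (b) gives $r_{\max}/G\le\exp(2\nu^{-1/5})$.
- Otherwise, part (c) gives $r_{\max}/G\le1+C'\nu^{-1/5}\log\nu$.

Each bound is $1+O\bigl((n+d)^{-1/6}\bigr)$. ∎

## 6. Tensors: proof of Theorem C

Counting parameters gives the lower bound
$$R_k(n)\ge\frac{n^k}{k(n-1)+1}\ge\frac{n^{k-1}}k+\frac{k-1}{k^2}\,n^{k-2}.$$

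For the upper bound, fix $k$ and take $h,t,H$ from Lemma 6. Put $q=\lceil n/h\rceil$, $N=qh$ and $V=K^{\mathbb Z/q}\otimes H$. A multilinear form $f$ on $V^k$ consists of blocks $f_y\in(H^{\otimes k})^*$, indexed by $y\in(\mathbb Z/q)^k$. Let
$$\Lambda=\{x\in(\mathbb Z/q)^k:\ x_1+\dots+x_k=0\}.$$
We construct a regular zero in three steps, with all weights equal to $1$.

**Step 1: the blocks outside $\Lambda$.** Choose general $w^j_{l,a}\in H^k$ for $1\le j\le t$, $1\le l\le k$ and $a\in\mathbb Z/q$. For $x\in\Lambda$, put
$$v^j(x)=\sum_{l=1}^kw^j_{l,x_l}\in H^k,\qquad p^j(x)=\bigl(\mathbf e_{x_i}\otimes v^j(x)_i\bigr)_{i=1}^k\in V^k.$$
This gives $tq^{k-1}=N^{k-1}/k$ points.

Suppose $f$ is singular at these points, and let $y\notin\Lambda$. For each $i$, there is a unique $x^{(i)}\in\Lambda$ that differs from $y$ only in coordinate $i$. Differentiating in the $i$th argument at $p^j(x^{(i)})$ shows that $f_y$ vanishes on $E_i(v^j(x^{(i)}))$.

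Among the $kt$ vectors $v^j(x^{(i)})$, the parameter $w^j_{i,a}$ with $a=x^{(i)}_i$ occurs only in $v^j(x^{(i)})$, because $a\ne y_i$. So these vectors are jointly general. Lemma 6 gives $f_y=0$.

**Step 2: the blocks in $\Lambda$.** For $1\le a\le h$, put $z_a=\bigl(\sum_{c\in\mathbb Z/q}\mathbf e_c\bigr)\otimes\mathbf e_a$. Add the $hN^{k-2}$ points
$$(z_a,b_2,\dots,b_{k-1},0),$$
where the $b_i$ range over a basis of $V$. Evaluation at each of these points is zero.

If $f$ is also singular at these points, then $f(z_a,\cdot,\dots,\cdot)=0$ for every $a$. This says that $\sum_{y_1}f_{(y_1,\dots,y_k)}=0$ for all $y_2,\dots,y_k$. Exactly one index in each such sum lies in $\Lambda$, and the other blocks vanish by Step 1. Thus $f=0$, and our list is regular.

**Step 3: cancellation.** Let $T\in V^{\otimes k}$ be the sum of the evaluations at the points chosen so far. We show that $T$ has rank $O_k(q)$.

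Fix coordinates $a_1,\dots,a_k\in\{1,\dots,h\}$. The corresponding $q\times\dots\times q$ subtensor of $T$ has entries
$$\mathbf 1_\Lambda(x)\sum_{j=1}^t\prod_{i=1}^k\sum_{l=1}^k\bigl(w^j_{l,x_l}\bigr)_{i,a_i}.$$
Expanding the product gives $tk^k$ terms of the form $\mathbf 1_\Lambda(x)\,\varphi_1(x_1)\cdots\varphi_k(x_k)$.

Represent the $x_i$ by integers in $[0,q-1]$. Then $\mathbf 1_\Lambda$ is a function of the integer $\sigma=\sum_i x_i\in[0,kq-1]$. By the Vandermonde determinant, it is a linear combination of the $kq$ functions $\lambda^\sigma=\prod_i\lambda^{x_i}$, for $\lambda=1,\dots,kq$. So each term has rank at most $kq$, and
$$\operatorname{rank}T\le h^k\,t\,k^{k+1}q.$$

Append a shortest decomposition of $-T$. The list stays regular and is now a regular zero. By Lemma 1,
$$R_k(n)\le R_k(N)\le\frac{N^{k-1}}k+hN^{k-2}+h^ktk^{k+1}q=\frac{n^{k-1}}k+O_k(n^{k-2}).$$
This proves the first assertion.

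**Growing order.** We use the following theorem of Blomenhofer and Casarotti [BC, Theorem 1.1]. If an irreducible cone of dimension $D$ is invariant in an irreducible representation $W$ of a group, then the generic rank with respect to that cone is at most $\dim W/D+D$.

For large $k$, put $s=\lceil\log_2k\rceil$, $k'=k-s$ and $D=k'(n-1)+1$. Apply Lemma 3 to the multilinear forms in the first $s$ and the last $k'$ arguments. With (F3), this gives
$$R_k(n)\le(n^s+1)\Bigl(\frac{n^{k'}}D+D\Bigr)\le\frac{n^k}{k(n-1)+1}\cdot\frac k{k'}\Bigl(1+\frac1k\Bigr)\bigl(1+k^22^{2-k'}\bigr).$$
The last three factors tend to $1$ as $k\to\infty$, uniformly in $n\ge2$. Together with the result for each fixed $k$, this proves the second assertion. ∎

## References

- [AH] J. Alexander, A. Hirschowitz, *Polynomial interpolation in several variables*, J. Algebraic Geom. 4 (1995).
- [AOP] H. Abo, G. Ottaviani, C. Peterson, *Induction for secant varieties of Segre varieties*, Trans. Amer. Math. Soc. 361 (2009).
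- [BC] A. Taveira Blomenhofer, A. Casarotti, *Nondefectivity of invariant secant varieties*, arXiv:2312.12335.
- [BD] E. Ballico, A. De Paris, *Generic power sum decompositions and bounds for the Waring rank*, arXiv:1312.3494.
- [BHMT] J. Buczyński, K. Han, M. Mella, Z. Teitler, *On the locus of points of high rank*, arXiv:1703.02829.
- [BM] J. Buczyński, M. Michałek, *The asymptotics of maximal rank of three-way tensors*, arXiv:2611.34052.
- [BS] D. Brosch, B. Shapiro, *A uniform bound for sums of powers of complex forms*, arXiv:2612.09441.
- [BT] G. Blekherman, Z. Teitler, *On maximum, typical and generic ranks*, Math. Ann. 362 (2015).
- [CCG] E. Carlini, M. V. Catalisano, A. V. Geramita, *The solution to the Waring problem for monomials and the sum of coprime monomials*, J. Algebra 370 (2012).
- [DP] A. De Paris, *The asymptotic leading term for maximum rank of ternary forms of a given degree*, arXiv:1510.08048.
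- [Dr] J. Draisma, *A tropical approach to secant dimensions*, J. Pure Appl. Algebra 212 (2008).
- [FF] P. Frankl, Z. Füredi, *An exact result for 3-graphs*, Discrete Math. 50 (1984).
- [J] J. Jelisiejew, *An upper bound for the Waring rank of a form*, Arch. Math. 102 (2014).
- [L1] J. Li, *Upper bounds on the Strassen CP rank gap and symmetric rank gap of third-order tensors*, arXiv:2611.04502.
- [L2] J. Li, *Upper bounds on the Comon rank gap of real symmetric third-order tensors*, arXiv:2610.14002.
- [St] V. Strassen, *Rank and optimal computation of generic tensors*, Linear Algebra Appl. 52/53 (1983).
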